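\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Sph{\mathbb{S}}
\def\p{\mathfrak{p}}
\def\eps{\varepsilon}
\def\vol{\mathrm{vol}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\Jac{\operatorname{Jac}}
\def\dist{\operatorname{dist}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title{Minimal Volume Entropy on Symmetric Spaces\\ of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the minimal entropy conjecture up to a factor tending to $1$ with the dimension for the symmetric spaces
of all quasi-split simple groups, and up to the factor $0.86$ for all irreducible symmetric spaces of large
dimension.
\\

Nous d\'emontrons la conjecture de l'entropie minimale \`a un facteur pr\`es qui tend vers $1$ avec la dimension
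pour les espaces sym\'etriques des groupes simples quasi-d\'eploy\'es, et au facteur $0{,}86$ pr\`es pour tous les
espaces sym\'etriques irr\'eductibles de grande dimension.
\end{abstract}

\paragraph{1. Introduction} Let $(W,g)$ be a closed connected oriented Riemannian $n$-manifold. Its volume entropy
$h(g)$ is the exponential growth rate of the volume of balls in its universal cover. Let $X$ be an irreducible
symmetric space of noncompact type and dimension $n$. We denote by $c(X)$ the largest constant $c$ such that
$$h(g)^n\,\vol(W,g)\;\geq\; c^n\,|\deg f|\;h(g_0)^n\,\vol(M,g_0)\eqno(*)$$
for every closed oriented quotient $(M,g_0)$ of $X$, every $(W,g)$ and every continuous map $f:W\to M$. Clearly
$c(X)\leq 1$. The minimal entropy conjecture, which goes back to A.~Katok, M.~Gromov, and G.~Besson, G.~Courtois
and S.~Gallot, predicts that $c(X)=1$ (see \cite{CF3}).

This was proved by Katok \cite{Kat} for metrics on surfaces, and by Besson, Courtois and Gallot \cite{BCG} in rank
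one. Products of rank one spaces are treated by C.~Connell and B.~Farb \cite{CF1} when no factor is a plane, and by
L.~Merlin \cite{Mer} when all factors are planes. For irreducible spaces of higher rank, the closest earlier result
is the degree theorem of Connell and Farb \cite{CF2}, which gives $c(X)>0$ unless $X=SL_3(\R)/SO(3)$. Their
constant depends on $X$, and we know of no published lower bound for $c(X)$ which is uniform in the dimension.

\vspace{0.1 in} We establish the conjecture asymptotically. Let us call \emph{Grassmannians} the symmetric spaces
of $SO(p,q)$, $SU(p,q)$ and $Sp(p,q)$, with $p\leq q$.

\medskip
\noindent\textbf{Theorem.} {\it Let $X$ run through a sequence of irreducible symmetric spaces of noncompact type
whose dimension tends to infinity. If there is no subsequence of Grassmannians along which $q/p$ has a limit in
$]1,\infty[$, then
$$\lim c(X)=1.$$
In all cases, $\liminf c(X)\geq 2e^{-5/6}>0.86$.}
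\medskip

The first statement covers all quasi-split groups, in particular the complex groups and the Siegel upper
half-spaces. The theorem falls short of the conjecture itself: we do not prove $c(X)=1$ for any given space of
higher rank, and we do not treat the equality case.

The second statement comes from a determinant inequality for the barycenter map of \cite{BCG,CF2} (section 3). For
the first one we build a different map (section 4). We view a boundary point as a flag, and cut a measure on flags
into boundedly many pieces with small covariance. Each piece gives a barycenter for each subspace of the flag, and
we take the center of mass \cite{Kar} of all these points. Barycenters of measures on subspaces are used in
statistics \cite{Tyl,AMR}. Our way of cutting combines the pinning lemma of A.~Montanari \cite{Mon} and of
P.~Raghavendra and N.~Tan \cite{RT} with the iteration in the strong regularity lemma \cite{AFKS}.

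\paragraph{2. Volume entropy and barycenters}
Let $r$ be the rank of $X$, and normalize $g_0$ by $h(g_0)^2=n$. The group $\Gamma=\pi_1W$ acts on $X$ through $f$.
Passing to finite covers, we may assume that it acts through the identity component $G$ of the isometry group. Let
$\Sph$ be the unit sphere of the real Hilbert space $\ell^2(\Gamma)$. For a $C^1$ map $F:\Sph\to X$, put
$\Jac F=\det(dF\,dF^*)^{1/2}$. We denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the trace norm and the Hilbert--Schmidt
norm of a linear map. The following reduction is that of \cite{BCG}.

\begin{lem}\label{sphere}
If there is a $\Gamma$-equivariant $C^1$ map $F:\Sph\to X$ with $\Jac F\leq(2/c)^n$, then $(*)$ holds.
\end{lem}

\noindent{\it Proof.} Fix $y_0\in\tilde W$ and $s>h(g)$. Send $y\in\tilde W$ to the unit vector proportional to
$\gamma\mapsto e^{-s\dist(y,\gamma y_0)/2}$. This map is equivariant and Lipschitz, and its differential has
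Hilbert--Schmidt norm at most $s/2$ almost everywhere. Its composition with $F$ descends to a map homotopic to $f$,
with Jacobian at most $(2/c)^n(s/2\sqrt n)^n$. Integrate over $W$ and let $s$ tend to $h(g)$. \qed

\vspace{0.1 in} Let $\Theta$ be the Furstenberg boundary of $X$, and $2\rho$ the sum of the positive roots with
multiplicities, so that $|2\rho|=h(g_0)$. For a chamber $\theta\in\Theta$, let $b_\theta$ be $\sqrt n$ times the
Busemann function of the direction of $\rho$ in $\theta$, vanishing at a fixed point $o$. Let $\psi_\theta$ be its
gradient and $K_\theta$ its Hessian. If $\mathcal R_v\geq0$ is the opposite of the Jacobi operator of a tangent
vector $v$, then $K_\theta=\mathcal R_{\psi_\theta}^{1/2}$.

At each point there is an orthonormal basis $(e_i)$ \emph{adapted to $\theta$}. Its first $r$ vectors span the flat
containing $\psi_\theta$, and for $v$ in this flat and $i>r$ we have $\mathcal R_ve_i=\alpha_i(v)^2e_i$, where
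$\alpha_i$ is a positive root. The nonzero eigenvalues of $K_\theta$ are thus $k_i=\langle\alpha_i,2\rho\rangle$,
$i>r$, and their sum is $n$.

Let $\nu_\gamma$ be the probability measure on $\Theta$ invariant under the stabilizer of $\gamma o$. To
$\phi\in\Sph$ we associate $\mu=\sum_\gamma\phi(\gamma)^2\nu_\gamma$. By the Cauchy--Schwarz inequality, the
derivative of $\mu$ along a tangent vector $w$ is $u_w\mu$, where
\begin{equation}\label{score}
\|u_w\|_{L^2(\mu)}\leq2\|w\|.
\end{equation}
The vectors $\psi_\theta$ span the tangent space and $\mu$ has full support. Hence
$$K=\int K_\theta\,d\mu\qquad\mbox{and}\qquad H=\int\psi_\theta\otimes\psi_\theta\,d\mu$$
are positive definite, of trace $n$. Each function $\int b_\theta\,d\nu_\gamma$ is strictly convex and critical at
$\gamma o$, so it has positive slope at infinity along every ray. The same is then true of $\int b_\theta\,d\mu$,
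which therefore has a unique minimum $x_0=x_0(\phi)$, the \emph{barycenter}. From now on $K$ and $H$ are taken at
$x_0$. The map $x_0$ is smooth and equivariant, and its differential $\zeta$ satisfies
\begin{equation}\label{bary}
K\zeta(w)=-\int\psi_\theta\,u_w\,d\mu,\qquad \zeta\zeta^*\leq4K^{-1}HK^{-1}.
\end{equation}

Let $-\lambda$ be the Einstein constant of $X$. Define a linear map $\Phi$ on symmetric endomorphisms by
$\Phi(v\otimes v)=\mathcal R_v/\lambda$. It is self-adjoint, and it preserves positivity, the trace and the
identity. Put $\omega=\max|\alpha_i|^2/\lambda$. In an adapted basis,
\begin{equation}\label{flat}
0\leq\sum_{i\leq r}\Phi(e_i\otimes e_i)\leq\omega.
\end{equation}

\begin{lem}\label{det}
Let $B$ be positive definite, and let $D$ be diagonal in an orthonormal basis $(e_i)$, with entries $d_i\geq0$. Put
$l_i(B)=\tr(\Phi(e_i\otimes e_i)\log B)$. Then
$$\det(\Phi(B)+D)\geq\prod_{i=1}^n\big(\exp l_i(B)+d_i\big).$$
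\end{lem}

\noindent{\it Proof.} For a unit vector $v$, the operator $\Phi(v\otimes v)$ is nonnegative of trace one. By the
inequality of the arithmetic and geometric means,
$$\log\langle\Phi(B)v,v\rangle=\log\tr(\Phi(v\otimes v)B)\geq\tr(\Phi(v\otimes v)\log B).$$
Sum this over an orthonormal eigenbasis of the principal submatrix $\Phi(B)_I$, where $I\subset\{1,\dots,n\}$. We
obtain $\log\det\Phi(B)_I\geq\sum_{i\in I}l_i(B)$. Finally,
$\det(\Phi(B)+D)=\sum_I\det\Phi(B)_I\prod_{i\notin I}d_i$. \qed

\paragraph{3. A lower bound for all spaces}
From now on $X$ runs through a sequence with $n\to\infty$, and we pass freely to subsequences. For $i>r$, put
$y_i=k_i/2\lambda$ and $\bar y_i=\min(y_i,1-y_i)$.

\begin{lem}\label{roots}
We have $r=O(\sqrt n)$ and $\omega=O(1/\sqrt n)$. The $\bar y_i$ are positive, and for every $t>0$ at most $Ctn$ of
them are at most $t$, with $C$ absolute. Every limit of their empirical distribution stochastically dominates the
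uniform law on $[0,\frac12]$. For Grassmannians with $q/p\to\infty$, the limit is the Dirac mass at $\frac12$.
\end{lem}

\noindent{\it Proof.} For large $n$ the space is classical, and we use the tables in \cite[Ch.~X]{Hel}. Since $y_i$
and $\omega$ are scale invariant, we may compute them with the usual coordinates $\epsilon_j$ orthonormal. Write
$\lambda_0$ for $\lambda$ in that scale.

In type $A_r$, with multiplicity $d\leq4$, we have $\lambda_0=d(r+1)$, and the root $\epsilon_k-\epsilon_j$ has
$y=(k-j)/(r+1)$. The claims are immediate, and the limit law is uniform.

Otherwise the positive roots are $\epsilon_k\pm\epsilon_j$ $(j<k)$, $\epsilon_j$ and $2\epsilon_j$, with
multiplicities $d\in\{1,2,4\}$, $b$ and $a\leq3$. Here $b=d(q-p)$ for Grassmannians, and $b\leq4$ in the other
cases. Then $\lambda_0=2d(r-1)+b+4a$ and $\langle\epsilon_j,2\rho\rangle=2d(j-1)+b+2a$, whence
$$y(\epsilon_k-\epsilon_j)=\frac{d(k-j)}{\lambda_0},\qquad
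1-y(\epsilon_k+\epsilon_j)=\frac{d(2r-j-k)+2a}{\lambda_0},$$
$$y(2\epsilon_j)=2y(\epsilon_j)=\frac{2d(j-1)+b+2a}{\lambda_0}.$$
The number $n$ is comparable to $\lambda_0r$, and $r=O(\lambda_0)$, which gives the first two claims. Each
$2\lambda_0\bar y_i$ is a positive integer. Apart from the roots $\epsilon_j$, each value occurs $O(r)$ times. The
roots $\epsilon_j$ contribute $br$ indices, and one of them has $\bar y\leq t$ only if $b\leq2\lambda_0t$. This
proves the counting bound.

Suppose that $2d(r-1)/\lambda_0\to\vartheta$. If $\vartheta=0$, which is the case when $q/p\to\infty$, then almost
all indices come from the roots $\epsilon_j$, and their $y$ tends to $\frac12$. If $\vartheta>0$, the counting
measure of the $\bar y_i$, divided by $\lambda_0r/2$, tends to the measure of mass $2-\vartheta$ on $[0,\frac12]$
with density
$$2\Big(1-\frac t\vartheta\Big)_++2\Big(1-\frac{1-t}\vartheta\Big)_+
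+\frac{4(1-\vartheta)}\vartheta\,\mathbf 1_{t\geq(1-\vartheta)/2}.$$
This density is at most $2$ before $(1-\vartheta)/2$, and at least $2/\vartheta$ afterwards. The uniform density
$2(2-\vartheta)$ lies between these two values, so the domination follows. \qed

\vspace{0.1 in}\noindent Since $\sum k_i=n$, the lemma also gives $1\leq2\lambda=O(1)$. It shows moreover that
$\log\bar y_i$ is uniformly integrable for the empirical distribution.

\begin{prop}\label{general}
We have $\Jac x_0\leq(2/c+o(1))^n$ on $\Sph$, with $c=2e^{-5/6}$. For Grassmannians with $q/p\to\infty$, the same
holds with $c=1$.
\end{prop}

\noindent{\it Proof.} As $\Phi(H)=\lambda^{-1}\int K_\theta^2\,d\mu$, we can write
$$K=\int\big(\Phi(H/2)+D_\theta\big)\,d\mu,\qquad D_\theta=K_\theta-K_\theta^2/2\lambda.$$
The nonzero eigenvalues of $D_\theta$ are $d_i=2\lambda y_i(1-y_i)$, and taking traces gives $\sum d_i=n/2$. By
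concavity of $\log\det$, there is a $\theta$ with $\det K\geq\det(\Phi(H/2)+D_\theta)$. Apply Lemma~\ref{det} in a
basis adapted to $\theta$. With $t=\frac12-\omega$, bound the factors with $i>r$ by
$$\tfrac12\exp l_i(H)+d_i\geq\Big(\frac{\exp l_i(H)}{2t}\Big)^t\Big(\frac{d_i}{1-t}\Big)^{1-t}.$$
This yields
$$\log\det K\geq\tr(Q\log H)+\frac12\sum_{i>r}\log2d_i-o(n),$$
where $Q=t+(1-t)\sum_{i\leq r}\Phi(e_i\otimes e_i)$. By (\ref{flat}), $0\leq\frac12-Q\leq\omega$. As
$\log H\leq H$, it follows that $\tr(Q\log H)\geq\frac12\log\det H-\omega n$.

Put $w_i=4y_i(1-y_i)$. Then $2d_i=nw_i/\sum w_j$ and $\log(n/\sum w_j)\geq1-\frac1n\sum w_j$. Therefore, by
(\ref{bary}),
$$\log\Jac x_0\leq n\log2-\frac12\sum_{i>r}(\log w_i-w_i+1)+o(n).$$
The summand is an increasing function of $\bar y_i$. It vanishes at $\frac12$, and its mean for the uniform law on
$[0,\frac12]$ is $\log4-\frac53$. We conclude by Lemma~\ref{roots}. \qed

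\paragraph{4. Barycenters of subspaces}
In this section and the next, $X$ runs through one classical family, with $q/p\to1$ if it consists of
Grassmannians.

Let $E$ be the space of Hermitian $N\times N$ matrices. Put $\tau=\frac1N\tr$ and $|a|^2=\tau(a^*a)$, and let
$\|a\|$ be the operator norm. Let $Y=\exp E$ be the symmetric space of inner products on $\C^N$. We identify its
tangent space at $T$ with $(E,|\cdot|)$ through $a\mapsto T^{1/2}aT^{1/2}$, which is the parallel transport from
$1$. Lengths now refer to this metric, unless we mention $g_0$.

The standard representation realizes $X$ as the totally geodesic submanifold $\exp\p$ of $Y$. Here $\p$ is the space
of traceless matrices fixed by a group $\Sigma$ of order at most $4$. This group is generated by at most one
involution $a\mapsto\pm U\bar aU^*$, with $U$ unitary, and at most one involution $a\mapsto-JaJ$, with
$J=J^*=J^{-1}$ and $\tau(J)\to0$. We need three facts about these models.

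First, the formulas for $2\rho$ show that the entropy of $X$ in the induced metric is $(1+o(1))\,n/\sqrt3$. So
$g_0$ is $(1+o(1))\,n/3$ times this metric.

Second, $n\sim N^2/|\Sigma|$. For an orthonormal basis of $E$ we have $\sum eae=N^2\tau(a)$ and
$\sum ea\bar e=Na^t$. Averaging over $\Sigma$, we get for an orthonormal basis $(e_i)$ of $\p$ and for bounded $a$
that $\frac1n\sum e_iae_i=\tau(a)-\tau(Ja)J+o(1)$, the middle term being absent if there is no $J$. Hence, for
$\chi\in E$ with $0\leq\chi\leq1$,
\begin{equation}\label{irred}
\frac1n\sum_i|[\chi,e_i]|^2\geq2\big(\tau(\chi^2)-\tau(\chi)^2\big)-o(1).
\end{equation}

Third, the eigenvalues of the matrix $\psi_\theta$ at the point $1$ have multiplicities $o(N)$, and their gaps are
at least a fixed negative power of $N$. The partial sums of its eigenspaces form a flag which depends equivariantly
on $\theta$.

For $a\in E$ with eigenvalues $a_i$, the \emph{multiplier} $\varphi(a_i,a_j)$ is the operator on $E$ which
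multiplies by this number the $(i,j)$ entry in an eigenbasis of $a$. Suppose that $\varphi$ is smooth and that
$\|a\|$ is bounded. Expanding $\varphi$ in a Fourier series, we see that the multiplier is bounded on
$(E,\|\cdot\|)$ and is Lipschitz in $a$, uniformly in $N$.

Let $a=\log_xT$ and $t=(a_i-a_j)/2$. By the Jacobi equation, the Hessian $\mathcal H_T$ of
$\frac12\dist(\cdot,T)^2$ at $x$ is the multiplier $t\coth t$. The derivative $A_T$ of $\log_xT$ with respect to
$T$ is the parallel transport followed by the multiplier $t/\sinh t$. The last function is positive definite, so
\emph{$A_T$ is an average of unitary conjugations} (compare \cite{BP}).

For a subspace $V$ of dimension $sN$, put $b_V(T)=\frac1N(\log\det T|_V-s\log\det T)$. Let $P$ be the orthogonal
projection onto $T^{1/2}V$. The function $b_V$ is convex, with gradient $P-s$ and Hessian
$a\mapsto\frac12(Pa+aP)-PaP$.

\vspace{0.1 in} We now define the map. It depends on integers $\ell_0,L$ and on real numbers $R\geq1$ and
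$0<\eta\leq\frac12$, none of which depends on $N$. Choose members $V_\ell(\theta)$ of the flag, for
$0<\ell<\ell_0$, of dimensions $s_\ell N$ with $s_\ell\to\ell/\ell_0$. Put $\sigma_\ell=s_\ell(1-s_\ell)$ and
$s_*=1/2\ell_0$. Fix a smooth odd function $\chi_0$ with $0\leq\chi_0'\leq1$, equal to the identity on $[0,s_*/4]$
and constant on $[s_*/2,\infty[$. Put $\beta(t)=t+R\chi_0(t)$, let $\Xi$ be the primitive of $\beta^{-1}$ vanishing
at $0$, and set
$$\Omega(x_0,T)=\tau\big(\Xi(\log_{x_0}T)\big).$$
Take coordinates with $x_0=1$, and let $a=\log T$. The gradient of $\Omega$ in $T$ is $\beta^{-1}(a)$. Its
derivatives with respect to $T$ and $x_0$ are the multipliers $S$ and $-S'$, where
$$S=\frac{\beta^{-1}(a_i)-\beta^{-1}(a_j)}{a_i-a_j}\;t\coth t,\qquad
S'=\frac{\beta^{-1}(a_i)-\beta^{-1}(a_j)}{a_i-a_j}\;\frac t{\sinh t}.$$
In particular $S\geq(1+R)^{-1}$ and $0\leq S'\leq\min(1,S)$.

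Fix $\ell$ and drop it from the notation. Put $m_1=0$ and $m_{j+1}=m_j+9^{m_j}L$. Draw $\theta$ with law $\mu$, and
independent standard Gaussian vectors $Z_1,Z_2,\dots$ in $E$. We define random bits $z_m$ and points $T_j$
inductively. Let $\mathcal F_m$ be generated by the first $m$ pairs $(Z_i,z_i)$, and let $\mu_m$ be the law of
$\theta$ given $\mathcal F_m$. Let $T_j$ be the minimum on $Y$ of
\begin{equation}\label{objective}
\int b_{V(\theta)}\,d\mu_{m_j}+\Omega(x_0,\cdot),
\end{equation}
and let $P_j=P_j(\theta)$ be the projection attached to $V(\theta)$ at $T_j$. For $m_j<m\leq m_{j+1}$, let $z_m=1$
with conditional probability $\frac12+\frac14\sin\langle Z_m,P_j-s\rangle$. Note that $\mu_m\leq3^m\mu$. With
$\bar P_j=\int P_j\,d\mu_{m_j}$, the minimum satisfies
\begin{equation}\label{critical}
\log T_j=-\beta(\bar P_j-s),\qquad\mbox{so that}\quad\|\log T_j\|\leq1+R.
\end{equation}

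Finally, choose independently $\ell$ with probability proportional to $\sigma_\ell$, and $j$ uniformly in
$\{1,\dots,L\}$. Write $T,P,\bar P$ for the resulting $T_j,P_j,\bar P_j$. We define $F(\phi)$ as the minimum on $X$
of
$$x\mapsto\eta\dist(x,x_0)^2+(1-\eta)\,\E\dist(x,T)^2.$$
Each $Z_m$ is only used as a standard Gaussian tangent vector at $T_j$. So the law of $T$ does not depend on the
coordinates, and $F$ is equivariant. For fixed bits and Gaussian vectors, $T$ is smooth in $\phi$, with derivatives
locally bounded by polynomials in the $|Z_m|$. Hence $F$ is $C^1$.

The Hessian of (\ref{objective}) at its minimum is $D-\Psi$, where
$$Da=\tfrac12(\bar Pa+a\bar P)-\bar Pa\bar P+Sa,\qquad\Psi a=\int(P-\bar P)\,a\,(P-\bar P)\,d\mu_{m_j}.$$
The next two lemmas say that $\Psi$ is negligible, and that $D$ is close to the scalar $\sigma$ when $\bar P$ is
close to $s$.

\begin{lem}\label{pure}
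We can write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1a=\E[q\,a\,q\,|\,\mathcal F_{m_j}]$ for a random $q\in E$ with
$\|q\|\leq1$ and $\E|q|^2\leq2(R+4)^2/L$, and where $\E\big(3^{m_j}\|\Psi_2\|_2\big)\leq N\sqrt{2/L}$.
\end{lem}

\noindent{\it Proof.} Fix $\ell$. The expected minimum value $\mathcal E_j$ of (\ref{objective}) lies in
$[-1-R,0]$. For $m_j\leq m\leq m_{j+1}$, the matrices $q_{j,m}=\int P_j\,d\mu_m-\bar P_j$ form a martingale. Call
$q_j$ its last term. At the point $T_j$, the function (\ref{objective}) of index $j+1$ has expected value
$\mathcal E_j$ and gradient $q_j$. Its Hessian is at most $R+4$ along the geodesic of velocity $-q_j$, up to time
$1$. Thus $\mathcal E_{j+1}\leq\mathcal E_j-\E|q_j|^2/2(R+4)$, and $\sum_j\E|q_j|^2\leq2(R+4)^2$.

Fix $j$, and let $\mathcal C_m$ be the covariance operator of $P_j$ under $\mu_m$. If $|v|^2=|v'|^2=\sigma$, then
$$\E\sin\langle Z,v\rangle\sin\langle Z,v'\rangle=e^{-\sigma}\sinh\langle v,v'\rangle.$$
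The kernel $\sinh\langle v,v'\rangle-\langle v,v'\rangle$ is positive semidefinite. Consequently
$$\E|q_{j,m+1}-q_{j,m}|^2\geq\tfrac14\,\E\big|\mathrm{Cov}_{\mu_m}(P_j,\sin\langle Z_{m+1},P_j-s\rangle)\big|^2
\geq\tfrac18\,\E\|\mathcal C_m\|_2^2.$$
The left sides add up to at most $\frac14$. So some $m\in[m_j,m_{j+1}[$ has
$\E\|\mathcal C_m\|_2^2\leq2/(9^{m_j}L)$. Take $q=q_{j,m}$, and note that $\E|q_{j,m}|^2\leq\E|q_j|^2$.

By the law of total covariance, $\Psi_2=\Psi-\Psi_1$ is the conditional mean of the operator defined like $\Psi$
with $\mu_m$ in place of $\mu_{m_j}$. That operator has Hilbert--Schmidt norm $N\|\mathcal C_m\|_2$, because the
scalar product of $a\mapsto vav$ and $a\mapsto v'av'$ is $N^2\langle v,v'\rangle^2$. \qed

\begin{lem}\label{mult}
There is a constant $C_0$, depending only on $\ell_0$, such that $D\geq1/C_0$ and, for all $a\in E$ with
$\|a\|\leq1$,
$$|D^{-1}a-a/\sigma|+\frac1N\|D^{-1}S'\|_2\leq C_0\big(|\bar P-s|+1/R\big).$$
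\end{lem}

\noindent{\it Proof.} Let $p_i\in[0,1]$ be the eigenvalues of $\bar P$. By (\ref{critical}), $D$, $S$ and $S'$ are
multipliers in an eigenbasis of $\bar P$, and
$$D_{ik}=\tfrac12\big(p_i(1-p_k)+p_k(1-p_i)\big)+S_{ik}.$$
If $p_i-s$ and $p_k-s$ are both at least $s_*/2$, or both at most $-s_*/2$, then $S_{ik}\geq1$. Otherwise the first
term is at least $s_*^2/8$. This bounds $D$ from below. If both numbers lie in $[-s_*/4,s_*/4]$, then
$S_{ik}\leq1/R+|p_i-p_k|$. It follows that in all cases
$$|1/D_{ik}-1/\sigma|+S'_{ik}/D_{ik}\leq C\big(|p_i-s|+|p_k-s|+1/R\big),$$
with $C$ depending only on $\ell_0$. Square and sum, using that the rows of $a$ have Euclidean norm at most one.
\qed

\vspace{0.1 in}\noindent For $\Lambda\geq1$, define a second norm on the tangent spaces of $\Sph$ by
$$\|w\|_\Lambda^2=\|w\|^2+\Lambda^{-2}g_0(\zeta w,\zeta w).$$

\begin{prop}\label{main}
Given $\eps>0$ and $\Lambda\geq1$, one can choose $\ell_0,\eta,R,L$ so that the following holds for large $n$. On
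every tangent $n$-plane of $\Sph$, the determinant of $dF$ with respect to $\|\cdot\|_\Lambda$ and $g_0$ is at most
$(2e^{3\eps})^n$ in absolute value.
\end{prop}

\noindent{\it Proof.} We restrict all differentials to the given plane, endowed with $\|\cdot\|_\Lambda$. Then
$\|\zeta\|_2\leq2\Lambda$. By (\ref{score}) and Bessel's inequality, every random $a\in E$ satisfies
\begin{equation}\label{bessel}
\|\E(a\,u)\|_1\leq\sqrt n\,\|\E(a\,u)\|_2\leq2\sqrt n\,\big(\E\,|\E[a|\theta]|^2\big)^{1/2},
\end{equation}
where $\E(a\,u)$ denotes the map $w\mapsto\E(a\,u_w(\theta))$. Below, $O(1)$ may depend on all the parameters, but
not on $N$.

Keeping the bits and the Gaussian vectors fixed, let $\xi=dT$. Let $u'(\theta)$ be the differential of the
logarithm of the conditional probability of the first $m_j$ bits given $\theta$. Differentiating the equation of
the minimum of (\ref{objective}), we get
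\begin{equation}\label{xi}
(D-\Psi)\,\xi=S'\zeta-\int(P-\bar P)(u+u')\,d\mu_{m_j},\qquad D-\Psi\geq(1+R)^{-1}.
\end{equation}
The form $u'(\theta)$ is a sum of bounded multiples of forms $\langle Z_m,dP_i\rangle$, with $i<j$ and $m>m_i$.
Here $Z_m$ is independent of $dP_i$, and $\|dP_i\|_2=O(\|dT_i\|_2)$ by (\ref{critical}). By induction on $j$, using
(\ref{xi}) and $\mu_m\leq3^m\mu$, the Gaussian means of $\|\xi\|_2^2$ and $\|u'(\theta)\|_2^2$ are $O(1)$,
uniformly in $\theta$ and in the bits.

Let $x=F(\phi)$, and let $\mathcal H$ be the compression to $\p$ of
$\eta\mathcal H_{x_0}+(1-\eta)\E\mathcal H_T$. Then $\mathcal H\,dF$ is the projection on $\p$ of
\begin{equation}\label{dF}
\eta A_{x_0}\zeta+(1-\eta)\,\E(A_T\xi)+(1-\eta)\,\E\big((\log_xT)(u+u')\big).
\end{equation}

Let us bound the trace norm of (\ref{dF}). The first term contributes at most $2\eta\Lambda\sqrt n$. The terms
containing $u'$, here and in (\ref{xi}), are averages of rank one maps, and contribute $O(1)$. If $a$ is a bounded
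function of the bits and the Gaussian vectors alone, then $\|\E(a\,u)\|_1=O(1)$. Indeed, for fixed Gaussian vectors
this map is a sum of boundedly many rank one maps of bounded norm. This disposes of the last term of (\ref{dF}).

Put $\alpha=\int(P-\bar P)u\,d\mu_{m_j}$. What remains of $\xi$ is
$$-\alpha/\sigma\;+\;\big[(1/\sigma-D^{-1})\alpha+D^{-1}S'\zeta\big]\;+\;(D-\Psi)^{-1}\Psi D^{-1}(S'\zeta-\alpha).$$
We apply $\E A_T$ to these three terms in turn.

In the first one, we may replace $\bar P$ by $s$ at the cost $O(1)$. Since $A_T$ is an average of unitary
conjugations,
$$\E\big[A_T(P-s)/\sigma\,\big|\,\theta\big]=\frac{\sum_\ell(Q_\ell-s_\ell)}{\sum_\ell\sigma_\ell},\qquad
0\leq Q_\ell\leq1,\quad\tau(Q_\ell)=s_\ell.$$
Now $\langle Q_\ell-s_\ell,Q_{\ell'}-s_{\ell'}\rangle\leq\min(s_\ell,s_{\ell'})-s_\ell s_{\ell'}$. The integral of
$\min(s,s')-ss'$ over the unit square is $\frac1{12}$, and $\int_0^1s(1-s)\,ds=\frac16$. So we can fix $\ell_0$
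such that, by (\ref{bessel}), this term contributes at most $2\sqrt{3n}\,(1+\eps/2)$.

For $\delta>0$, let $\pi_\delta$ be the probability that $|\bar P-s|>\delta$. By (\ref{bessel}) and
Lemma~\ref{mult}, the second term contributes at most $C_1\sqrt n\,(\delta+\sqrt{\pi_\delta}+1/R)$, where $C_1$
depends only on $\ell_0$ and $\Lambda$.

For the third term we use Lemma~\ref{pure}. Let $C_2$ denote constants depending only on $\ell_0,\Lambda,R$. We
have $\|D^{-1}(S'\zeta-\alpha)\|_2\leq C_23^{m_j}$, so $\Psi_2$ contributes at most $C_2\sqrt{n/L}$. The same bound
holds for $\Psi_1D^{-1}S'\zeta$, since $\E\|\Psi_1\|_2\leq N\,\E|q|^2$. As $D^{-1}$ is a smooth multiplier,
$\|D^{-1}(P-\bar P)\|\leq C_2$. Hence
$$|\Psi_1D^{-1}(P-\bar P)|\leq C_2\,\E\big[\,|q|\;\big|\,\mathcal F_{m_j}\big],$$
and by (\ref{bessel}) the term $\Psi_1D^{-1}\alpha$ also contributes at most $C_2\sqrt{n/L}$.

Fix $\eta$ and $\delta$ small in terms of $\eps,\ell_0,\Lambda$. For every large $R$, every $L$ large in terms of
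$R$, and every $n$ large in terms of $L$, we have shown that
\begin{equation}\label{trace}
\|\mathcal H\,dF\|_1\leq2\sqrt{3n}\,\big(1+\eps+C_1\sqrt{\pi_\delta}\big).
\end{equation}

It remains to absorb $\sqrt{\pi_\delta}$ in $\det\mathcal H$. Put $\delta'=\delta^2/4$, which we may assume less
than $s_*/4$. Suppose that $|\bar P-s|>\delta$. This matrix is traceless, of operator norm at most one. So it has
at least $\delta'N$ eigenvalues above $\delta'$, and as many below $-\delta'$. By (\ref{critical}), the same holds
for $\log T$ with $\pm\delta'R$. Let $i=\lceil\delta'N/2\rceil$. By Weyl's inequalities for the singular values of
a product, one of the matrices $\log_xx_0$ and $\log_xT$ has its $i$-th largest and $i$-th smallest eigenvalues at
distance at least $\delta'R$.

Apply to that matrix the function which rises linearly from $0$ to $1$ between these two eigenvalues and is
constant elsewhere. The result $\chi$ satisfies $\tau(\chi^2)-\tau(\chi)^2\geq\delta'^2/4$. Since
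$t\coth t\geq1+\frac14\min(|t|,t^2)$, we have, as soon as $\delta'R\geq2$,
$$\eta\mathcal H_{x_0}+(1-\eta)\mathcal H_T\geq1+\tfrac18\eta\delta'R\,(\ad\chi)^2.$$
The left side is at least $1$ in any case. Using the concavity of $\log\det$, the bounds $0\leq(\ad\chi)^2\leq1$,
and (\ref{irred}), we obtain
$$\log\det\mathcal H\geq n\,\pi_\delta\,\tfrac14\delta'^2\log\big(1+\tfrac18\eta\delta'R\big).$$
Choose $R$ so large that the right side is at least $n\pi_\delta C_1^2/4\eps$, hence at least
$n(C_1\sqrt{\pi_\delta}-\eps)$. Then (\ref{trace}) gives
$$|\det dF|\leq\frac{(\|\mathcal H\,dF\|_1/n)^n}{\det\mathcal H}\leq\big(2\sqrt{3/n}\;e^{2\eps}\big)^n.$$
Passing to $g_0$ multiplies lengths by $(1+o(1))\sqrt{n/3}$. \qed

\paragraph{5. Minimal volume entropy}
The two norms on $\Sph$ are far apart when $K$ has very small eigenvalues. We show that $F$ then contracts enough
other directions to make up for this. The parameters being fixed, we write $a\lesssim b$ if $a\leq N^Cb$ with $C$
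independent of $N$, $\Gamma$ and $\phi$. We keep coordinates in which $x_0=1$.

\begin{lem}\label{comm}
If $v\in\p$ and $\|w\|_\Lambda\leq1$, then $|dF(w)|\lesssim1$ and $|[v,dF(w)]|^2\lesssim\langle Kv,v\rangle$.
\end{lem}

\noindent{\it Proof.} The first bound follows from (\ref{trace}). Put $\Delta=\langle Kv,v\rangle^{1/2}$ and
$\Delta_\theta=|[v,\psi_\theta]|$. The operator $K_\theta$ is a fixed multiple of $|\ad\psi_\theta|$, and we extend
it by this formula to the Lie algebra of $G$. Its nonzero eigenvalues lie between two powers of $N$. So
$\int\Delta_\theta^2\,d\mu\lesssim\Delta^2$.

We first bound $c=[v,\zeta(w)]$. The absolute value of a self-adjoint operator is Lipschitz for the
Hilbert--Schmidt norm. Hence the commutator of $\ad v$ and $K_\theta$ has norm $\lesssim\Delta_\theta$. Applying
$\ad v$ to the equation in (\ref{bary}), we get $|Kc|\lesssim\Delta$. On the other hand, $v$ is at distance
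$\lesssim\Delta_\theta$ from a vector $v_0$ in the flat of $\psi_\theta$, and $[v_0,\zeta(w)]$ is orthogonal to the
kernel of $K_\theta$. Thus $|c|^2\lesssim\langle K_\theta c,c\rangle+\Delta_\theta^2$. Integrating gives
$|c|^2\lesssim\Delta|c|+\Delta^2$, that is, $|c|\lesssim\Delta$.

Now consider an equation $\mathcal G(a,b)=0$ between matrices, equivariant under simultaneous unitary conjugation.
Conjugating by $e^{itv}$ and differentiating gives
$$\partial_a\mathcal G\cdot[iv,a]=-\partial_b\mathcal G\cdot[iv,b].$$
We use this four times, holding fixed the measures on $\Theta$, the probabilities, and the scalars $u_w,u'_w$.

The projection $P^0$ onto $V(\theta)$ is a spectral projection of $\psi_\theta$, so
$|[v,P^0]|\lesssim\Delta_\theta$. We have
$$P=T^{1/2}P^0\,(P^0TP^0+1-P^0)^{-1}P^0T^{1/2}.$$
The point $T$ solves $\int(P-s)\,d\mu_{m_j}+\beta^{-1}(\log T)=0$, with the matrices $P^0$ as data. The matrix
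$\xi(w)$ solves (\ref{xi}), with data $P^0$, $T$ and $\zeta(w)$. In both cases the derivative in the unknown is
$D-\Psi\geq(1+R)^{-1}$. The coefficients are built by products, inverses, smooth functional calculus and smooth
multipliers, from matrices whose spectra stay in fixed compact sets by (\ref{critical}). Their derivatives are
therefore $\lesssim1$. By the Cauchy--Schwarz inequality and $\mu_m\leq3^m\mu$, we get $|[v,T]|\lesssim\Delta$, and
$|[v,\xi(w)]|\lesssim\Delta$ up to a polynomial in the $|Z_m|$.

The group $\Sigma$ acts isometrically on $Y$. It fixes $v$ and preserves the norms of commutators. Up to a scalar,
$F(\phi)$ is the center of mass in $Y$ of the average under $\Sigma$ of the measure
$\eta\,\delta_{x_0}+(1-\eta)\,\mathrm{law}(T)$. This center lies in the convex set $\{\|\log x\|\leq1+R\}$. It
solves $\E\log(x^{-1/2}T'x^{-1/2})=0$, where $T'$ has the averaged law. This equation and its linearization are
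equivariant, and their derivative in the unknown has an inverse of norm at most one. The same argument gives
$|[v,F(\phi)]|\lesssim\Delta$, and then $|[v,dF(w)]|\lesssim\Delta$. \qed

\begin{prop}\label{sharp}
For every $\eps>0$, the parameters can be chosen so that $\Jac F\leq(2e^{6\eps})^n$ on $\Sph$ for large $n$.
\end{prop}

\noindent{\it Proof.} We return to the metric $g_0$. By Lemma~\ref{roots}, there is $\kappa\in\,]0,\frac13[$ with
$\sum_{i>r}\log(1+3\kappa/k_i)\leq\eps n$. Choose $\Lambda$ with $2/(\Lambda\kappa)^2\leq\eps$, and then the
parameters as in Proposition~\ref{main}.

Fix a tangent $n$-plane. By (\ref{bary}), the ratio of the volume elements of the two norms on it is at most
$$\frac{\det\big((K+\kappa)^2+4H/\Lambda^2\big)^{1/2}}{\det K}\leq e^{\eps n}\det(1+\kappa K^{-1}).$$
Let $B=dF\,dF^*$, computed on this plane for $\|\cdot\|_\Lambda$ and viewed as an operator on $\p$. We may assume
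that $B$ is invertible. By Lemma~\ref{comm}, there is $C$ such that $B'=n^{-C}B$ satisfies $B'\leq\kappa$ and
$\Phi(B')\leq K$. The function $Q\mapsto\log\det(1+\kappa Q^{-1})$ is convex and decreasing, and
$K\geq\frac12\int(K_\theta+\Phi(B'))\,d\mu$. So for some $\theta$,
$$\det(1+\kappa K^{-1})\leq\frac{\det(K_\theta+3\kappa)}{\det(K_\theta+\Phi(B'))}
\leq\exp\Big(\eps n-\sum_{i\leq r}l_i(B')\Big)\leq e^{\eps n}(\det B')^{-\omega}.$$
Here we used Lemma~\ref{det}, and then (\ref{flat}) together with $\log B'\leq0$. Since $\omega\log n\to0$, the
determinant of $dF$ on our plane, for the original norm, is at most $e^{3\eps n}(\det B)^{1/2-\omega}$. By
Proposition~\ref{main}, $(\det B)^{1/2}\leq(2e^{3\eps})^n$. \qed

\vspace{0.1 in}\noindent{\it Proof of the Theorem.} All our estimates are uniform in $\Gamma$. The second statement
follows from Proposition~\ref{general} and Lemma~\ref{sphere}. Under the hypothesis of the first one, every
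subsequence has a further subsequence which either consists of Grassmannians with $q/p\to\infty$, or is as in
section 4. Apply Lemma~\ref{sphere} to the map of Proposition~\ref{general} in the former case, and to that of
Proposition~\ref{sharp} in the latter. \qed

\begin{cor}
The numbers $c(X)$ have a positive lower bound, as $X$ ranges over all irreducible symmetric spaces of noncompact
type.
\end{cor}

\noindent{\it Proof.} By the Theorem, only finitely many spaces have $c(X)\leq0.86$. For each $X$, the simplicial
volume of a closed quotient is a fixed positive multiple of its volume \cite{Gro,LS,Buc}. Moreover
$|\deg f|\,\|M\|\leq\|W\|\leq C_n\,h(g)^n\vol(W,g)$ by \cite{Gro}. So each $c(X)$ is positive. \qed

\paragraph{6. Entropy for products}
Let now $X=X_1\times\dots\times X_k$, with $X_i$ irreducible of dimension $n_i$. Scale the factors so that $X_i$
has entropy $\sqrt{n_i}$. The resulting metric $g_0$ has entropy $\sqrt n$, and it minimizes $h^n\vol$ among the
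symmetric metrics \cite{CF1}.

\begin{cor}
For every $\eps>0$ there is $n_0$ with the following property. If every $n_i$ is at least $n_0$, then $(*)$ holds
with $c=0.86$ for all closed oriented quotients of $X$, whatever the number of factors. If moreover the isometry
group of $X$ is quasi-split, it holds with $c=1-\eps$.
\end{cor}

\noindent{\it Proof.} Propositions~\ref{general} and~\ref{sharp} provide equivariant maps $F_i:\Sph\to X_i$ with
$\Jac F_i\leq(2/c)^{n_i}$. The determinant of a nonnegative symmetric matrix is at most the product of the
determinants of its diagonal blocks. So, as in \cite{CF1}, the map $(F_1,\dots,F_k)$ has Jacobian at most
$(2/c)^n$. The proof of Lemma~\ref{sphere} applies without change. \qed

\end{document}
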